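\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Principal kinematic inequalities for germs of closed sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in high dimension the principal kinematic formula for convex cones persists as a lower bound for arbitrary germs of closed sets. The probability that two randomly rotated germs have almost equal tangent directions is at least $e^{-o(n)}$ times a bilinear expression in their probabilities of being hit by random linear spaces. Neither convexity nor definability is assumed. We prove similar inequalities for any fixed number of sets, for Lipschitz functions on the sphere and for Euclidean motions.
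\end{abstract}

\maketitle

\section{Introduction}

A kinematic formula describes the intersection of two sets in random relative position by means of invariants attached to each set separately. The class of admissible sets has been enlarged several times:
\begin{itemize}
\item[-] convex bodies and convex cones (see \cite{SW});
\item[-] sets of positive reach (Federer \cite{Fed});
\item[-] subanalytic and definable sets (Fu \cite{Fu}, Br\"ocker and Kuppe \cite{BK});
\item[-] germs of closed definable sets (Dutertre \cite{Dut}, after the linear formulas of Comte \cite{Com} and of Comte and Merle \cite{CoM}).
\end{itemize}
Dutertre's formula reads
$$\sigma(X,Y,0)=\sum_{i=0}^n\Lambda_i^{\rm lim}(X,0)\cdot\sigma_{n-i}(Y,0).$$
The left-hand side is the mean Euler characteristic of the intersection, near the origin, of $X$ with a rotated and slightly translated copy of $Y$. Each factor on the right is obtained by testing a single germ against linear spaces.

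The problem behind such formulas is to find the probability that two sets meet. The Euler characteristic solves it for convex sets. In general it may vanish on a non-empty intersection, or be very large, or be undefined.

Let us recall the answer in the convex case. We need some notation:
\begin{itemize}
\item $\gamma,\gamma_1,\gamma_2,\ldots$ are independent Haar distributed elements of $SO(n)$,
\item for $1\le j\le n$, $\Sp^{j-1}$ is the unit sphere of $\R^j\subset\R^n$ and $\nu_j$ is its uniform probability measure,
\item for a compact set $X\subset\Sp^{n-1}$, $\tau_j(X)=\Prob(X\cap\gamma\R^j\neq\emptyset)$.
\end{itemize}
If $X$ and $Y$ are the links of two closed convex cones that are not linear spaces, the conic kinematic formula gives (see Remark \ref{RemSharp})
\begin{equation}\label{Convex}
\frac1{2n}\sum_{j=1}^n\tau_j(X)\,\tau_{n+1-j}(Y)\ \le\ \Prob(X\cap\gamma Y\ne\emptyset)\ \le\ \sum_{j=1}^n\tau_j(X)\,\tau_{n+1-j}(Y).
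\end{equation}
In \cite{ALMT}, Amelunxen, Lotz, McCoy and Tropp deduced from that formula that two convex cones meet with high probability once the sum of their statistical dimensions exceeds $n$ by a large multiple of $\sqrt n$. McCoy and Tropp \cite{MT} treated several cones. Without convexity, Gordon's theorem \cite{Gor} bounds $\tau_j$ from above. Mattila's intersection theorems (\cite{Mat}, Chapter 13) show that sets of large Hausdorff dimension meet with positive probability, but this probability may be very small.

It is therefore natural to ask whether anything of \eqref{Convex} remains when no assumption is made on $X$ and $Y$. The upper bound fails. We prove that the lower bound survives, at the exponential scale and up to an arbitrarily small angle.

Our first principal kinematic inequality (Theorem \ref{ThSets} and Corollary \ref{CorTwo}) is the following. For every $\epsilon>0$ there is $n_0$ such that, for $n\ge n_0$ and for \emph{all} non-empty compact sets $X,Y\subset\Sp^{n-1}$,
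$$\Prob\big(\dist(X,\gamma Y)\le\epsilon\big)\ \ge\ e^{-\epsilon n}\sum_{j=1}^n\tau_j(X)\,\tau_{n+1-j}(Y).$$
It applies to germs through their tangent cones, and $n_0$ does not depend on the complexity of the sets. It yields a dimension theorem for real germs (Corollary \ref{CorGerms}): if the codimensions of $r$ germs, as measured by random linear spaces, add up to at most $n$, then after independent rotations some direction is almost tangent to all of them, with probability exponentially close to $1$.

The second inequality concerns functions (Theorem \ref{ThFunctions}). It implies that for $1$-Lipschitz functions $u_1,\ldots,u_r$ on $\Sp^{n-1}$ and $j_1+\cdots+j_r=n$,
$$\E\max_{x\in\Sp^{n-1}}\sum_{i=1}^ru_i(\gamma_ix)\ \ge\ \sum_{i=1}^r\E\max_{x\in\Sp^{j_i-1}}u_i(\gamma x)-o(1),$$
where the error depends only on $r$ and $n$ (Corollary \ref{CorMax}). We also obtain a version for Euclidean motions (Theorem \ref{ThEuclid}). All these results are asymptotic. They give approximate rather than exact intersections, and the proof gives no explicit value of $n_0$.

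The tools come from the theory of spin glasses. We cut $\R^n$ into blocks and pass, a few blocks at a time, from a situation where the functions divide the coordinates among themselves to one where they share them. Each step is a cavity computation in the manner of Aizenman, Sims and Starr \cite{ASS}, with spherical blocks as in \cite{Che}. The Ghirlanda--Guerra identities \cite{GG} and Panchenko's ultrametricity and synchronization theorems \cite{PanB,PanS} reduce it to the case of Ruelle cascades. There the sign of the step comes from the concavity of a functional computed by Talagrand \cite{Tal}. This concavity is due to Chen and Mourrat \cite{ChM}, who used it to find the free energy of multi-species spherical models. A model with orthogonally invariant disorder is solved in \cite{OAI}. These works compute limits for specific random Hamiltonians. What is new here, to our knowledge, is a comparison that holds uniformly over all sets and all Lipschitz functions, for which no limit need exist.

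Our other conventions are these:
\begin{itemize}
\item distances and Lipschitz constants refer to the Euclidean norm $|\cdot|$,
\item $\mathbb B^n$ is the closed unit ball and $s_k$ is the volume of $\Sp^k$,
\item $r\ge2$ is a fixed integer, on which all constants may depend.
\end{itemize}

Section 2 states the known results that we use. The basic inequality is proved for cascades in Section 3, and for arbitrary linear Gaussian fields in Section 4. Section 5 passes from Gaussian matrices to rotations and contains the two principal inequalities. Section 6 gives consequences and discusses sharpness.

\section{Cascades and overlap arrays}

\subsection{Ruelle cascades}
Let $0<\zeta_1<\cdots<\zeta_k<\zeta_{k+1}=1$. The Ruelle cascade with these parameters is a random probability measure $(w_\alpha)$ on $\mathbb N^k$ (\cite{PanB}, Section 2.3). We write $\alpha|l=(\alpha_1,\ldots,\alpha_l)$. Let $g_1,\ldots,g_k$ be centered Gaussian vectors in a Euclidean space. For $\beta\in\mathbb N^l$ let $g_\beta$ be a copy of $g_l$, all these copies being independent of each other and of the cascade, and put $z_\alpha=\sum_lg_{\alpha|l}$. For a function $F$, set
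$$F^{(k)}=F,\qquad F^{(l-1)}(z)=\frac1{\zeta_l}\log\E\exp\big(\zeta_lF^{(l)}(z+g_l)\big),\qquad\mathcal RF=F^{(0)}(0).$$

\begin{proposition}[\cite{PanB}, Theorems 2.6 and 2.9]\label{PropRec}
If $F$ is Lipschitz, then $\E\log\sum_\alpha w_\alpha e^{F(z_\alpha)}=\mathcal RF$. If $k=1$, $\zeta_1=m$, and the $W_\alpha$ are independent copies of a positive integrable variable $W$, independent of the cascade, then $\E\log\sum_\alpha w_\alpha W_\alpha=\frac1m\log\E W^m$.
\end{proposition}

The operator $\mathcal R$ is monotone, commutes with the addition of constants, and is additive on functions of independent groups of coordinates. Moreover
\begin{equation}\label{Subadd}
\mathcal R\log(e^{F}+e^{F'}+e^{F''})\le\max(\mathcal RF,\mathcal RF',\mathcal RF'')+\zeta_1^{-1}\log3.
\end{equation}
Indeed $t\mapsto t^{\zeta_1}$ is subadditive, and $\exp(\zeta_1F^{(l-1)})$ is an $L^{\zeta_l/\zeta_1}$ norm of $\exp(\zeta_1F^{(l)})$, so that Minkowski's inequality applies at each level.

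\begin{definition}
{\rm A \emph{path} is a function $p=\sum_{l=1}^k\Delta_l\mathbf 1_{[\zeta_l,1]}$ on $[0,1]$, with $\Delta_l\ge0$. We write $\mathcal R_p$ for the operator $\mathcal R$ when $g_l$ has covariance $\Delta_lI$. For $d\ge1$ we set
$$F_d(z)=\log\int e^{\sqrt d\langle x,z\rangle}d\nu_d(x)\quad(z\in\R^d),\qquad\psi_d(p)=\frac1d\mathcal R_pF_d-\frac{p(1)}2.$$}
\end{definition}

Adding a level with $\Delta_l=0$ changes nothing, so finitely many paths can always be written with the same $\zeta_l$. The next estimate goes back to Guerra.

\begin{proposition}[\cite{Mou}, Proposition 2.1]\label{PropLip}
For all $d$ and all paths $p,p'$, we have $|\psi_d(p)-\psi_d(p')|\le\frac12\|p-p'\|_{L^1}$.
\end{proposition}

\subsection{Synchronization}
For $L>0$, let $\Omega_L$ be the set of $a=(a_1,\ldots,a_r)\in(\ell^2)^r$ with $|a_i|\le L$ for all $i$. A \emph{discrete measure} is a probability measure on $\Omega_L$ carried by a countable set. Let $G$ be a random discrete measure and, given $G$, let $a^1,a^2,\ldots$ be independent with law $G$. The \emph{overlap array} of $G$ is
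$$R_{l,l'}=\big(\langle a_i^l,a_i^{l'}\rangle/L^2\big)_{1\le i\le r}\in[-1,1]^r,\qquad l\ne l'.$$
A random array satisfies the \emph{Ghirlanda--Guerra identities} if
\begin{equation}\label{GGid}
q\,\E\big[fQ(R_{1,q+1})\big]-\E f\cdot\E Q(R_{1,2})-\sum_{l=2}^q\E\big[fQ(R_{1,l})\big]=0
\end{equation}
for every $q\ge2$, every monomial $f$ in the coordinates of $(R_{l,l'})_{l\neq l'\le q}$ and every monomial $Q$ on $\R^r$. Monomials have coefficient $1$. By density, \eqref{GGid} then holds for all bounded measurable $f$ and $Q$.

Let $p_i=\sum_l\Delta_{i,l}\mathbf 1_{[\zeta_l,1]}$, $1\le i\le r$, be paths bounded by $L^2$, and let $(e_\beta)$ be orthonormal vectors. We put $a_i(\alpha)=\sum_l\sqrt{\Delta_{i,l}}\,e_{\alpha|l}$ and we call $\sum_\alpha w_\alpha\delta_{a(\alpha)}$ a \emph{cascade measure}.

\begin{theorem}[Panchenko]\label{ThPan}
If a limit in law of overlap arrays satisfies the Ghirlanda--Guerra identities, then it is a limit in law of overlap arrays of cascade measures.
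\end{theorem}
\proof Complete the $r$ coordinate arrays $R^i$ by $1$ on the diagonal. They are positive semi-definite and jointly exchangeable. Let $\bar R$ be their average. By \cite{PanS}, Theorem 4, we have $R^i=\chi_i(\bar R)$ for non-decreasing Lipschitz functions $\chi_i:[0,1]\to[0,1]$. By \cite{PanB}, Section 2.4, the off-diagonal part of $\bar R$ is the limit in law of the overlap arrays of any sequence of Ruelle cascades whose overlap distributions tend to the law of $\bar R_{1,2}$. We choose such a sequence with $\zeta_1\to0$. If $p$ is the path of one of these cascades, we take $p_i=L^2\chi_i\circ p$ on $[\zeta_1,1]$ and $p_i=0$ on $[0,\zeta_1[$. \endproof

\subsection{Concentration and regularization}
There is a universal $c>0$ such that every function $F$ on $SO(n)^r$, $n\ge3$, that is $1$-Lipschitz for the Hilbert--Schmidt norm satisfies
\begin{equation}\label{Conc}
\Prob(|F-\E F|\ge t)\le2e^{-cnt^2}
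\end{equation}
(\cite{Mec}, Theorem 5.17). We also need a smoothing whose constants do not depend on the dimension.

\begin{proposition}[Lasry and Lions \cite{LL}]\label{PropLL}
For $L,\delta>0$ there is $K$ such that every bounded $L$-Lipschitz function on a Hilbert space is at uniform distance at most $\delta$ from an $L$-Lipschitz function with $K$-Lipschitz gradient.
\end{proposition}

\section{An inequality for cascades}

The limit in the next lemma is due to Talagrand \cite{Tal} and its concavity to Chen and Mourrat \cite{ChM}. We include a proof of both facts.

\begin{lemma}\label{LemPsi}
Let $p$ be a path, let $c_l=\sum_{i\le l}\zeta_i\Delta_i$ and, for $\kappa>0$, let
$$P(\kappa)=\frac12\Big[\kappa+c_k-1-\log\kappa+\sum_{l=1}^k\Big(\frac1{\zeta_l}-\frac1{\zeta_{l+1}}\Big)\log\Big(1+\frac{c_l}\kappa\Big)\Big].$$
Then $\psi_d(p)$ tends to $\psi(p)=\min P-p(1)/2$ as $d\to\infty$. The convergence is uniform on every uniformly bounded set of paths, and $\psi$ is concave.
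\end{lemma}
\proof Let $\xi$ be a standard Gaussian vector in $\R^d$ and let $\lambda=\kappa+c_k$. For an interval $J$, set
$$F_{\kappa,J}(z)=\log\E\Big[\mathbf 1_{\{|\xi|^2/d\in J\}}\exp\Big(\langle\xi,z\rangle-\frac{\lambda-1}2(|\xi|^2-d)\Big)\Big].$$
Then $F_{\kappa,\R}(z)=|z|^2/(2\lambda)+\frac d2(\lambda-1-\log\lambda)$. With $c_0=0$, level $l$ of the recursion transforms
$$\frac{|z|^2}{2(\kappa+c_l)}\quad\hbox{into}\quad\frac{|z|^2}{2(\kappa+c_{l-1})}+\frac d{2\zeta_l}\log\frac{\kappa+c_l}{\kappa+c_{l-1}}.$$
A summation by parts gives $\mathcal R_pF_{\kappa,\R}=dP(\kappa)$. The function $P$ tends to $+\infty$ at $0$ and at $+\infty$. We fix a minimum point $\kappa$ and a number $t\in]0,1[$.

Since $F_d(z)$ is a non-decreasing function of $|z|$, polar coordinates give
$$F_{\kappa,\R}(z)\ge F_d(z)-|\lambda-1|\,td/2+\log\Prob(1\le|\xi|^2/d\le1+t),$$
$$F_{\kappa,[1-t,1+t]}(z)\le F_d(\sqrt{1+t}\,z)+|\lambda-1|\,td/2.$$
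The probability tends to $1/2$ and $t$ is arbitrary, so the first inequality yields $\limsup\psi_d(p)\le\psi(p)$.

For $0<h<\kappa$ we have
$$F_{\kappa,]1+t,\infty[}\le F_{\kappa-h,\R}-htd/2,\qquad F_{\kappa,[0,1-t[}\le F_{\kappa+h,\R}-htd/2.$$
As $P'(\kappa)=0$, we can choose $h$, independently of $d$, so that the images of these two functions under $\mathcal R_p$ are at most $d(P(\kappa)-ht/4)$. By \eqref{Subadd}, for $d$ large,
$$\mathcal R_pF_{\kappa,[1-t,1+t]}\ge dP(\kappa)-\zeta_1^{-1}\log3.$$
Hence $\liminf d^{-1}\mathcal R_{(1+t)p}F_d\ge P(\kappa)-|\lambda-1|t/2$. Using Proposition \ref{PropLip} and letting $t\to0$, we get $\liminf\psi_d(p)\ge\psi(p)$.

A uniformly bounded set of monotone functions is totally bounded in $L^1$, so Proposition \ref{PropLip} makes the convergence uniform. Finally, for fixed $\kappa$ and fixed $\zeta_l$, the quantity $P(\kappa)-p(1)/2$ is concave in $(\Delta_1,\ldots,\Delta_k)$, and an infimum of concave functions is concave. \endproof

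We call a decomposition $d=d_1+\cdots+d_r$ into integers \emph{$\theta$-balanced} if $d_i\ge\theta d$ for all $i$.

\begin{corollary}\label{CorCascade}
For $L,\theta,\eta>0$ there is $d_0$ such that, for $d\ge d_0$, for every $\theta$-balanced decomposition of $d$ and all paths $p_1,\ldots,p_r$ bounded by $L^2$,
$$d\,\psi_d\Big(\sum_ip_i\Big)\ \ge\ \sum_id_i\,\psi_{d_i}\Big(\frac d{d_i}p_i\Big)-\eta d.$$
\end{corollary}
\proof By concavity, $\psi(\sum p_i)\ge\sum\frac{d_i}d\psi(\frac d{d_i}p_i)$. All the paths involved are bounded by $L^2/\theta$, so the uniform convergence applies. \endproof

\section{A Gaussian kinematic inequality}

We extend Corollary \ref{CorCascade} from cascade measures to all measures. We fix $L,\theta,\eta$, an integer $d\ge d_0$ and a $\theta$-balanced decomposition of $d$. Let us introduce two probability measures on the set of $\xi=(\xi_1,\ldots,\xi_r)\in(\R^d)^r$:
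\begin{itemize}
\item under $\rho_0$, the $\xi_i$ are independent and $\xi_i$ is uniform on $\sqrt d\,\Sp^{d_i-1}$,
\item under $\rho_1$, the $\xi_i$ are all equal and uniform on $\sqrt d\,\Sp^{d-1}$.
\end{itemize}
In both cases $|\xi_i|^2=d$ for every $i$. Let $\Gamma_1,\ldots,\Gamma_r$ be independent $d\times\infty$ standard Gaussian matrices. For $\iota\in\{0,1\}$, $a\in\Omega_L$ and a discrete measure $G$, we set
$$\Phi_\iota(a)=\int\exp\sum_i\Big(\langle\xi_i,\Gamma_ia_i\rangle-\frac d2|a_i|^2\Big)d\rho_\iota(\xi),\qquad C_\iota(G)=\E\log\int\Phi_\iota\,dG.$$
By Jensen's inequality, $\E\Phi_\iota(a)^{\pm2}$ is bounded uniformly in $a$, and $-rdL^2\le C_\iota(G)\le0$. For a cascade measure, Proposition \ref{PropRec} gives
$$\E C_1(G)=d\,\psi_d\Big(\sum_ip_i\Big),\qquad\E C_0(G)=\sum_id_i\,\psi_{d_i}\Big(\frac d{d_i}p_i\Big).$$
Therefore
\begin{equation}\label{OnCascades}
\E[C_1(G)-C_0(G)]\ge-\eta d\quad\hbox{for every cascade measure }G.
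\end{equation}

\subsection{Three lemmas}

\begin{lemma}\label{LemCont}
If the overlap arrays of a sequence of random discrete measures $G_k$ converge in law, then $\E C_\iota(G_k)$ converges, and its limit depends only on the limit law.
\end{lemma}
\proof Let $G$ be a discrete measure and let $a^1,\ldots,a^q$ be independent with law $G$. Adjoin new orthonormal vectors $e_1,\ldots,e_q$ to $\ell^2$, with new Gaussian columns in the $\Gamma_i$, and put
$$\hat a_i^l=a_i^l+(L^2-|a_i^l|^2)^{1/2}e_l.$$
Given the old columns, the variables $\Phi_\iota(\hat a^l)$ are independent. Their common mean is $W=\int\Phi_\iota\,dG$, because $|\xi_i|^2=d$. Their average $W_q$ thus satisfies $\E(W_q-W)^2=O(1/q)$. We have
$$|\log W_q-\log W|\le|W_q-W|\,(W_q^{-1}+W^{-1}),$$
and $\E W_q^{-2}$, $\E W^{-2}$ are bounded by Jensen's inequality. So $C_\iota(G)=\E\log W_q+O(q^{-1/2})$, uniformly in $G$. The Gaussian expectation of $\log W_q$ is a continuous function of the Gram matrices of the $\hat a_i^l$, that is, of $(R_{l,l'})_{l\ne l'\le q}$, on a compact set. The lemma follows. \endproof

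Next we adapt the usual Ghirlanda--Guerra perturbation (\cite{PanB}, Section 3.2). We subtract the variance, as in \cite{Mou}, so that the norms $|a_i|$ need not be constant. Let $Q_1,Q_2,\ldots$ be the non-constant monomials on $\R^r$. We write $Q_v(a,a')$ for the value of $Q_v$ at $(\langle a_i,a_i'\rangle/L^2)_i$. This is a positive semi-definite kernel bounded by $1$. Let $h_1,h_2,\ldots$ be independent centered Gaussian processes with these covariances. For an integer $S$, let $x$ be uniform in $[1,2]^S$ and set
$$t_v=S2^{-v}x_v,\qquad H(a)=\sum_{v=1}^S\Big(t_vh_v(a)-\frac{t_v^2}2Q_v(a,a)\Big).$$
We denote by $G^H$ the probability measure proportional to $e^HG$. Jensen's inequality, used in both directions, gives
\begin{equation}\label{Cost}
-S^2\le\E\log\int e^HdG\le0.
\end{equation}

\begin{lemma}\label{LemGG}
Fix $q$, $f$ and $Q=Q_v$. Let $\mathcal E(x)$ be the left-hand side of \eqref{GGid} for the overlap array of $G^H$, with $x$ fixed. Then $\E_x|\mathcal E(x)|=O(S^{-1/2})$, uniformly in the non-random discrete measure $G$.
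\end{lemma}
\proof We assume $S\ge4^v$, fix the $x_{v'}$ for $v'\neq v$, and write $t=t_v$ and $T=S2^{-v}$. In this proof $[\,\cdot\,]$ is the average over independent samples from $G^H$. Put
$$Y(a)=h_v(a)-tQ_v(a,a),\qquad\phi(t)=\log\int e^HdG+\frac{t^2}2.$$
Then $\phi'=[Y]+t$ and $\phi''\ge[(Y-[Y])^2]$. Gaussian integration by parts gives
$$\E[fY(a^1)]=t\,\E\Big[f\Big(\sum_{l=2}^qQ_v(a^1,a^l)-q\,Q_v(a^1,a^{q+1})\Big)\Big].$$
In particular $\E[Y]=-t\,\E[Q_v(a^1,a^2)]$, so $|\E\phi'|\le6T$ on $[0,3T]$. Since $|f|\le1$, we also get
$$t\,|\mathcal E(x)|\le\E\big[\,|Y-\E[Y]|\,\big]\le(\E\phi'')^{1/2}+\E|\phi'-\E\phi'|.$$
The mean of $\E\phi''$ over $t\in[T,2T]$ is at most $12$. For the last term, the convexity of $\phi$ gives, for $0<y\le T$,
$$|\phi'(t)-\E\phi'(t)|\le\E\phi'(t+y)-\E\phi'(t-y)+\frac1y\sum_{t'\in\{t-y,t,t+y\}}|\phi(t')-\E\phi(t')|.$$
By the Gaussian Poincar\'e inequality, the variance of $\phi(t')$ is $O(S^2)$. Thus the mean of $\E|\phi'-\E\phi'|$ over $[T,2T]$ is $O(y+S/y)$. We take $y=\sqrt S$ and divide by $t\ge T$. \endproof

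\begin{lemma}\label{LemStep}
There is $S$ such that $\E[C_1(G^H)-C_0(G^H)]\ge-2\eta d$ for every discrete measure $G$, the expectation being taken over $x$ and the $h_v$.
\end{lemma}
\proof Suppose that for each $S$ some $G_S$ violates this inequality. Since $C_1-C_0$ is bounded, the set of $x$ such that
\begin{equation}\label{Bad}
\E_h[C_1(G_S^H)-C_0(G_S^H)]<-3\eta d/2
\end{equation}
has measure bounded below by a positive constant. Enumerate the triples $(q,f,v)$, with corresponding errors $\mathcal E_1,\mathcal E_2,\ldots$ By Lemma \ref{LemGG}, the mean of $\sum_k2^{-k}\min(1,|\mathcal E_k(x)|)$ tends to $0$. We can therefore choose $x=x(S)$ satisfying \eqref{Bad} in such a way that this sum tends to $0$. Along a subsequence the overlap arrays of the $G_S^H$ converge in law, and the limit satisfies \eqref{GGid}. By Theorem \ref{ThPan}, Lemma \ref{LemCont} and \eqref{OnCascades}, the left-hand side of \eqref{Bad} has a limit that is at least $-\eta d$. This is a contradiction. \endproof

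\subsection{The inequality}
For an integer $M$, we regard $\rho_\iota^{\otimes M}$ as a measure on $(\R^{Md})^r$.

\begin{proposition}\label{PropGauss}
The following holds for all sufficiently large $M$. Let $D\geq1$, let $G$ be a Borel probability measure on $\Omega_L\cap(\R^D)^r$, let $\Gamma_1,\ldots,\Gamma_r$ be independent $Md\times D$ standard Gaussian matrices and let
$$W_\iota=\iint\exp\Big(\sum_i\langle\xi_i,\Gamma_ia_i\rangle\Big)d\rho_\iota^{\otimes M}(\xi)\,dG(a).$$
Then $\E W_1^m\ge e^{-3\eta Md}\,\E W_0^m$ for every $m\in]0,1[$.
\end{proposition}
\proof We take $S$ from Lemma \ref{LemStep} and $M\ge S^2/(\eta d)$. Let $(\Phi_0^b,\Phi_1^b)$, $1\le b\le M$, be independent copies of $(\Phi_0,\Phi_1)$, and put $\widetilde W_\iota(G)=\int\prod_b\Phi_\iota^b\,dG$.

{\bf First step:} We show that every discrete measure $G$ satisfies
\begin{equation}\label{LogForm}
\E\log\widetilde W_1(G)\ge\E\log\widetilde W_0(G)-3\eta Md.
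\end{equation}
By \eqref{Cost}, inserting the factor $e^H$ in either integral changes its expected logarithm by an amount in $[-S^2,0]$. After this insertion, we replace the factors $\Phi_0^b$ by $\Phi_1^b$ one at a time. One replacement changes the expected logarithm by
$$\E\big[C_1((G')^H)-C_0((G')^H)\big],$$
where $G'$ is $G$ reweighted by the other $M-1$ factors. As $G'$ is independent of $H$ and of the factor being replaced, Lemma \ref{LemStep} bounds this change below by $-2\eta d$. The total loss is at most $2\eta Md+S^2\le3\eta Md$.

{\bf Second step:} Let $G$ have finite support in $(\R^D)^r$. Choose isometric embeddings of $\R^D$ onto mutually orthogonal subspaces of $\ell^2$, indexed by $\alpha\in\mathbb N$, and let $G_\alpha$ be the images of $G$. The variables $\widetilde W_\iota(G_\alpha)$ are independent copies of $\widetilde W_\iota(G)$. Let $(w_\alpha)$ be an independent cascade with $k=1$ and $\zeta_1=m$. We apply \eqref{LogForm} to $\sum w_\alpha G_\alpha$ and average over the weights. Proposition \ref{PropRec} gives
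$$\frac1m\log\E\widetilde W_1(G)^m\ge\frac1m\log\E\widetilde W_0(G)^m-3\eta Md.$$
Applying this to $G$ reweighted by $\exp(\frac{Md}2\sum|a_i|^2)$, we obtain the statement for $G$.

{\bf Third step:} For a general $G$, we move each $a$ to a nearest point of a finite net. As the mesh tends to $0$, the corresponding variables $W_\iota$ converge in $L^1$, and the inequality passes to the limit. \endproof

\section{The principal kinematic inequalities}

We begin with a comparison of measures on a sphere.

\begin{lemma}\label{LemTransport}
Let $u$ be $L$-Lipschitz on $\Sp^{n-1}$, let $m\in]0,1[$ and let $2\le J\le n$. For a probability measure $\mu$ on $\Sp^{J-1}$, put $\mathcal N(\mu)=\E\big(\int e^{nu(\gamma x)}d\mu(x)\big)^m$. Then $\mathcal N(\mu)\le\mathcal N(\nu_J)$. If $\mu$ is the image of $\nu_J$ under a map $T$ and $w=\int|Tx-x|\,d\nu_J$, then $\mathcal N(\mu)\ge e^{-Lwn}\mathcal N(\nu_J)$.
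\end{lemma}
\proof We may replace $\gamma$ by $\gamma U$, where $U$ is Haar distributed in $SO(J)$ and independent of $\gamma$. The first inequality is then Jensen's inequality in $U$. For the second, fix $\gamma$, let $Z=\int e^{nu(\gamma y)}d\nu_J(y)$ and let $\pi$ be the probability measure $Z^{-1}e^{nu(\gamma y)}\nu_J$. Then
$$\int e^{nu(\gamma Ux)}d\mu(x)=\int e^{nu(\gamma UTU^{-1}y)}d\nu_J(y)\ge Z\exp\Big(-Ln\int|UTU^{-1}y-y|\,d\pi(y)\Big).$$
For every $y$, the mean of $|UTU^{-1}y-y|$ is $w$. We take the $m$-th power and apply Jensen's inequality in $U$ again. \endproof

\begin{theorem}\label{ThFunctions}
For $L,\epsilon>0$ and $m\in]0,1[$, there are $\delta>0$ and $n_0$ with the following property. Let $n\ge n_0$, let $u_1,\ldots,u_r$ be $L$-Lipschitz functions on $\Sp^{n-1}$, and let $j_1,\ldots,j_r\in\{1,\ldots,n\}$ satisfy $\sum j_i\le(1+\delta)n$. Then
$$\E\Big(\int e^{n\sum_iu_i(\gamma_ix)}d\nu_n(x)\Big)^m\ \ge\ e^{-\epsilon n}\prod_{i=1}^r\E\Big(\int e^{nu_i(\gamma x)}d\nu_{j_i}(x)\Big)^m.$$
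\end{theorem}
\proof We choose $0<\delta<1/(2r+8)$ so that
\begin{equation}\label{Delta}
(2r+4)\delta+rL\sqrt{2(r+6)\delta}\le\epsilon.
\end{equation}
We extend the $u_i$ to bounded $L$-Lipschitz functions on $\R^n$. By Proposition \ref{PropLL}, at the cost of a factor $e^{-2r\delta n}$, we may assume that their gradients are $K$-Lipschitz, with $K=K(L,\delta)$.

{\bf First step:} We choose the blocks. We use Section 4 with $L'=L\sqrt{2/\delta}$ in place of $L$, with $\theta=\delta/4$ and with $\eta=\delta$. Fix $d\ge\max(d_0,2/\delta^2)$. Fix $M$ such that Proposition \ref{PropGauss} holds for each of the finitely many $\theta$-balanced decompositions of $d$, and put $N=Md$. These numbers do not depend on $n$.

Let $\beta_i=(j_i+\delta n)/\sum_l(j_l+\delta n)$, so that $\beta_i\ge\delta/2$. Choose integers $d_i$ with sum $d$ and $|d_i-\beta_id|<1$. Then
$$d_i\ge(1-\delta)\beta_id\ge\theta d\ge1/(2\delta).$$
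Let $B$ be the largest multiple of $M$ such that $n'=Bd\le(1-\delta)n$. For $n$ large we have $n'\ge(1-2\delta)n\ge n/2$, and
\begin{equation}\label{Dim}
Bd_i\ge\frac{(1-\delta)(1-2\delta)}{1+(r+1)\delta}\,j_i\ge\big(1-(r+4)\delta\big)j_i.
\end{equation}
Given $\xi^1,\ldots,\xi^B\in(\R^d)^r$, we put $x_i=(\xi_i^1,\ldots,\xi_i^B,0)/\sqrt{n'}\in\R^n$. For $0\le t\le B/M$, we set
$$Z_t=\int e^{n\sum_iu_i(\gamma_ix_i)}\,d\big(\rho_1^{\otimes tM}\otimes\rho_0^{\otimes(B-tM)}\big).$$
In all these integrals the $x_i$ are unit vectors.

{\bf Second step:} We show that for $n$ large, uniformly in $t$ and in the data,
\begin{equation}\label{OneGroup}
\E Z_{t+1}^m\ge e^{-4\delta N}\,\E Z_t^m.
\end{equation}
The two measures differ on $M$ blocks, which occupy a set $I$ of $N$ coordinates. Let $\xi\in(\R^N)^r$ be the variable of these blocks and $\omega$ that of the other blocks. We condition on the columns of the $\gamma_i$ with index in $\{1,\ldots,n'\}\setminus I$. Let $E_i$ be the orthogonal complement of these columns of $\gamma_i$. Its dimension is $D=n-n'+N\ge\delta n+N$, and we identify it with $\R^D$. The columns with index in $I$ form independent uniformly distributed isometries $V_i:\R^N\to E_i$, and
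$$\gamma_ix_i=y_i+V_i\xi_i/\sqrt{n'},$$
where $y_i=y_i(\omega)$ is determined by the conditioning.

Let $a_i(\omega)$ be the orthogonal projection of $n(n'D)^{-1/2}\nabla u_i(y_i)$ onto $E_i$. Then $|a_i(\omega)|\le L'$. For $v\in E_i$ we write
$$nu_i(y_i+v/\sqrt{n'})=nu_i(y_i)+\sqrt D\langle a_i(\omega),v\rangle+q_i(\omega,v).$$
On the ball $|v|\le\sqrt N$, the remainder $q_i(\omega,\cdot)$ is bounded by $KN$ and is $2K\sqrt N$-Lipschitz. Let $\bar q_i(\omega)$ be its mean on the sphere $|v|=\sqrt N$ of $E_i$. Under both $\rho_0^{\otimes M}$ and $\rho_1^{\otimes M}$ we have $|\xi_i|^2=N$, so $V_i\xi_i$ is uniform on this same sphere. The Poincar\'e inequality gives, for fixed $(\omega,\xi)$,
\begin{equation}\label{Remainder}
\E\big(q_i(\omega,V_i\xi_i)-\bar q_i(\omega)\big)^2\le\frac{4K^2N^2}{D-1}.
\end{equation}
Let $G$ be the law of $\omega$ reweighted by $\exp\sum_i(nu_i(y_i)+\bar q_i(\omega))$, and let $Z_*$ be the normalizing constant. Both are determined by the conditioning. We have $Z_{t+\iota}=Z_*W'_\iota$ for $\iota\in\{0,1\}$, where
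$$W'_\iota=\iint e^{\Theta'}d\rho_\iota^{\otimes M}dG,\qquad\Theta'=\sum_i\Big(\langle\xi_i,\sqrt D\,V_i^{\top}a_i\rangle+q_i(\omega,V_i\xi_i)-\bar q_i\Big).$$

By polar decomposition, there are independent $N\times D$ standard Gaussian matrices $\Gamma_i=A_i\sqrt D\,V_i^{\top}$, where $A_i=(\Gamma_i\Gamma_i^{\top}/D)^{1/2}$ is independent of $V_i$. Put $\Theta=\sum\langle\xi_i,\Gamma_ia_i\rangle$ and define $W_\iota$ like $W'_\iota$, with $\Theta$ in place of $\Theta'$. Since $N$ is fixed, $A_i$ tends to the identity in $L^2$ as $D\to\infty$. Moreover
$$\E\langle A_i\xi_i-\xi_i,\sqrt D\,V_i^{\top}a_i\rangle^2=|a_i|^2\,\E|A_i\xi_i-\xi_i|^2.$$
Together with \eqref{Remainder}, this shows that $\E(\Theta-\Theta')^2\to0$, uniformly in $(\omega,\xi)$.

A coordinate $z$ of a uniform point of $\sqrt D\,\Sp^{D-1}$ satisfies $\E e^{\lambda z}\le e^{\lambda^2/2}$. Hence $\E e^{2\Theta'}$ is uniformly bounded, and so is $\E e^{2\Theta}$. From $|e^\Theta-e^{\Theta'}|\le|\Theta-\Theta'|(e^\Theta+e^{\Theta'})$, we get $\E|W_\iota-W'_\iota|\to0$ uniformly. Consequently
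$$|\E W_\iota^m-\E(W'_\iota)^m|\le(\E|W_\iota-W'_\iota|)^m\to0.$$
As $\Theta$ is centered, $\E W_\iota^m\ge1$ by Jensen's inequality, so the ratio of these two moments tends to $1$. Proposition \ref{PropGauss}, applied to the image of $G$ under $\omega\mapsto a(\omega)$, now gives $\E(W'_1)^m\ge e^{-4\delta N}\E(W'_0)^m$ for $n$ large. We multiply by $Z_*^m$ and remove the conditioning to obtain \eqref{OneGroup}.

{\bf Third step:} We compare the two ends. By \eqref{OneGroup},
$$\E Z_{B/M}^m\ge e^{-4\delta n}\,\E Z_0^m.$$
In $Z_{B/M}$ the $x_i$ are all equal. Replacing every $\gamma_i$ by $\gamma_iU$, with the same Haar rotation $U$, and using Jensen's inequality, we see that $\E Z_{B/M}^m$ is at most the left-hand side of the theorem.

On the other hand $\E Z_0^m=\prod_i\mathcal N_i(\mu_i)$, where $\mathcal N_i$ is the functional of Lemma \ref{LemTransport} for $u_i$. Up to a rotation, $\mu_i$ is the uniform measure on the product of $B$ spheres of radius $B^{-1/2}$ in $(\R^{d_i})^B$. Let $J=\max(j_i,Bd_i)$. Then $\mu_i$ is the image of $\nu_J$ under the map $T$ that rescales each of the first $B$ blocks $x^b\in\R^{d_i}$ to length $B^{-1/2}$ and sets the remaining coordinates to $0$. The mean norm of a standard Gaussian vector of $\R^k$ lies between $\sqrt{k-1}$ and $\sqrt k$, so $\int|x^b|\,d\nu_J\ge\sqrt{(d_i-1)/J}$. Using \eqref{Dim}, we find
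$$\int|Tx-x|^2d\nu_J=2-\frac2{\sqrt B}\sum_b\int|x^b|\,d\nu_J\le2-2\,\frac{B(d_i-1)}J\le2(r+6)\delta.$$
Lemma \ref{LemTransport} gives
$$\mathcal N_i(\mu_i)\ge e^{-Ln\sqrt{2(r+6)\delta}}\,\mathcal N_i(\nu_J)\ge e^{-Ln\sqrt{2(r+6)\delta}}\,\mathcal N_i(\nu_{j_i}).$$
By \eqref{Delta}, the product of all the losses is at least $e^{-\epsilon n}$. \endproof

We can now prove the inequality for sets.

\begin{theorem}\label{ThSets}
For $\epsilon>0$ there are $\delta>0$ and $n_0$ with the following property. Let $n\ge n_0$, let $X_1,\ldots,X_r\subset\Sp^{n-1}$ be non-empty compact sets, and let $j_1,\ldots,j_r\in\{1,\ldots,n\}$ satisfy $\sum j_i\le(1+\delta)n$. Then
$$\Prob\Big(\exists\,x\in\Sp^{n-1}:\ \dist(\gamma_ix,X_i)\le\epsilon\hbox{ for all }i\Big)\ \ge\ e^{-\epsilon n}\prod_{i=1}^r\tau_{j_i}(X_i).$$
\end{theorem}
\proof We may assume that $\epsilon\le1$. For $t\le1$ and $j\le n$, the sphere $\Sp^{j-1}$ is covered by at most $(3/t)^n$ balls of radius $t$ centered on it, so each such ball has $\nu_j$-measure at least $(t/3)^n$. Fixing $x$, we see that the probability $P$ in the statement is at least $(\epsilon/3)^{rn}$. Choose $m\in]0,1[$ so small that, with $L=m^{-2}$,
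$$e^{-mL\epsilon}\le(\epsilon/3)^r\qquad\hbox{and}\qquad(3eL)^{rm}\le e^{\epsilon/3}.$$
We apply Theorem \ref{ThFunctions} to $u_i=-L\dist(\cdot,X_i)$, with $\epsilon/3$ in place of $\epsilon$. Its left-hand side is at most $P+e^{-mL\epsilon n}\le2P$. If $\gamma\R^{j_i}$ meets $X_i$, integration over a ball of radius $1/L$ gives $\int e^{nu_i(\gamma x)}d\nu_{j_i}\ge(3eL)^{-n}$. Therefore $2P\ge e^{-2\epsilon n/3}\prod\tau_{j_i}(X_i)$, which is enough for $n$ large. \endproof

\begin{corollary}\label{CorTwo}
For $\epsilon>0$ and $n\ge n_0(\epsilon)$, all non-empty compact sets $X,Y\subset\Sp^{n-1}$ satisfy
$$\Prob\big(\dist(X,\gamma Y)\le\epsilon\big)\ \ge\ e^{-\epsilon n}\sum_{j=1}^n\tau_j(X)\,\tau_{n+1-j}(Y).$$
\end{corollary}
\proof Apply Theorem \ref{ThSets}, with $r=2$ and $\epsilon/2$, to the largest of the $n$ terms. \endproof

\section{More kinematic inequalities}

\subsection{Typical rotations}
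Concentration of measure removes the factor $e^{-\epsilon n}$ when the hitting probabilities are bounded below.

\begin{corollary}\label{CorMax}
For $\epsilon>0$ there are $\delta>0$ and $n_0$ with the following property. Let $n\ge n_0$, let $u_1,\ldots,u_r$ be $1$-Lipschitz on $\Sp^{n-1}$, and let $j_1,\ldots,j_r\in\{1,\ldots,n\}$ satisfy $\sum j_i\le(1+\delta)n$. Let $m_i$ be the mean, or a median, of $\max_{\gamma\Sp^{j_i-1}}u_i$. Then, with probability at least $1-2e^{-c\epsilon^2n/4}$, there is $x\in\Sp^{n-1}$ such that
$$u_i(\gamma_ix)\ge m_i-\epsilon\quad\hbox{for all }i.$$
\end{corollary}
\proof Let $0<\eta<\min(\epsilon/8,c\epsilon^2/16)$ and $X_i=\{u_i\ge m_i-\eta\}$. By \eqref{Conc}, $\tau_{j_i}(X_i)\ge1/2$ for $n$ large. The function $F=\max_x\min_i(u_i(\gamma_ix)-m_i)$ is $1$-Lipschitz on $SO(n)^r$, and Theorem \ref{ThSets} gives $\Prob(F\ge-2\eta)\ge2^{-r}e^{-\eta n}$. If $\E F<-\epsilon/2$, then \eqref{Conc} bounds this probability by $2e^{-c\epsilon^2n/16}$, which is impossible for $n$ large. So $\E F\ge-\epsilon/2$, and we apply \eqref{Conc} once more. \endproof

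\begin{definition}
{\rm Let $(X,0)\subset(\R^n,0)$ be the germ of a closed set in which $0$ is not isolated. Let $X^*\subset\Sp^{n-1}$ be the set of limits of $x/|x|$ as $x\in X\setminus\{0\}$ tends to $0$. The \emph{typical codimension} of $X$ is
$${\rm tc}(X,0)=\min\{j\ \vert\ \tau_j(X^*)\ge1/2\}-1.$$}
\end{definition}

For a linear space this is the codimension. For a convex cone it is $n$ minus the statistical dimension, up to $O(\sqrt n)$ (\cite{ALMT}, Theorem I).

\begin{corollary}\label{CorGerms}
Let $\epsilon>0$ and $n\ge n_0(\epsilon)$. If $\sum_{i=1}^r{\rm tc}(X_i,0)\le n$, then with probability at least $1-2e^{-c\epsilon^2n/4}$ some unit vector lies within $\epsilon$ of all the sets $(\gamma_iX_i)^*$.
\end{corollary}
\proof Take $u_i=-\dist(\cdot,X_i^*)$, $j_i={\rm tc}(X_i,0)+1$ and $m_i=0$ in Corollary \ref{CorMax}, and replace $\gamma_i$ by its inverse. \endproof

In asymptotic convex geometry, sections of a body are classically compared with averages or intersections of its rotations, up to constant factors \cite{MS,Ver}. We get such a comparison with constant $1$. Let ${\rm rad}(A)=\max_{x\in A}|x|$.

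\begin{corollary}
Let $\epsilon>0$, $R\ge1$ and $n\ge n_0(\epsilon,R)$. Let $A$ be a convex body with $\mathbb B^n\subset A\subset R\,\mathbb B^n$, and let $\varrho$ be a median of ${\rm rad}(A\cap\gamma\R^{\lceil n/r\rceil})$. With probability exponentially close to $1$,
$${\rm rad}(\gamma_1A\cap\cdots\cap\gamma_rA)\ge(1-\epsilon)\varrho.$$
\end{corollary}
\proof The gauge of $A$ is $1$-Lipschitz. Apply Corollary \ref{CorMax} to its negative, with $m_i=-1/\varrho$ and error $\epsilon/R$. \endproof

\subsection{Euclidean motions}
For a non-empty compact set $X\subset\R^n$, let $\Pi_k(X)$ be the mean $k$-dimensional volume of its orthogonal projection onto $\gamma\R^k$, with $\Pi_0(X)=1$.

\begin{theorem}\label{ThEuclid}
For $\epsilon>0$ and $n\ge n_0(\epsilon)$, all non-empty compact sets $X,Y\subset\mathbb B^n$ satisfy
$$\E\,{\rm vol}\big\{z\in\R^n\ \vert\ \dist(X,\gamma Y+z)\le\epsilon\big\}\ \ge\ e^{-\epsilon n}\sum_{k=0}^n\frac{s_ks_{n-k}}{2s_n}\,\Pi_k(X)\,\Pi_{n-k}(Y).$$
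\end{theorem}
For convex bodies and $\epsilon=0$ the two sides are equal: this is the classical principal kinematic formula.

\proof Let $t>0$ be small in terms of $\epsilon$. Let $\widehat X,\widehat Y\subset\Sp^n$ be the images of $X,Y$ under $x\mapsto(tx,1)/|(tx,1)|$. A uniform linear space of codimension $k\geq1$ in $\R^{n+1}$ cuts $\R^n\times\{1\}$ along an affine space with uniform direction. Given this direction, the foot point $y$ of the affine space has the density $(s_{n-k}/s_n)(1+|y|^2)^{-(n+1)/2}$ in the orthogonal $k$-plane. Hence, for $0\le k\le n$,
$$\tau_{n+1-k}(\widehat X)\ge(1+t^2)^{-(n+1)/2}\,\frac{s_{n-k}}{s_n}\,t^k\,\Pi_k(X),$$
and similarly for $Y$.

A Haar rotation of $\R^{n+1}$ can be written $U_w\gamma$, where $\gamma\in SO(n)$ fixes the pole $e=(0,1)$, $w$ is uniform in $\Sp^n$ and independent of $\gamma$, and $U_w$ is the rotation of the plane spanned by $e$ and $w$ that sends $e$ to $w$. Suppose that $\dist(\widehat X,U_w\gamma\widehat Y)\le t^2$. Then $|w-e|\le3t$. Let $tz$ be the projection of $w$ to $\R^n$. The points of $\widehat X$ and $U_w\gamma\widehat Y$ project to $tx+O(t^3)$ and $t(\gamma y+z)+O(t^3)$, with absolute constants. So $\dist(X,\gamma Y+z)\le\epsilon$. On the cap $|w-e|\le3t$, the density of $z$ is at most $2t^n/s_n$.

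Let $\mathcal V$ be the left-hand side of the theorem. Corollary \ref{CorTwo}, applied in $\R^{n+1}$ with $t^2$ in place of $\epsilon$, gives
$$\frac{2t^n}{s_n}\,\mathcal V\ \ge\ e^{-2t^2(n+1)}\sum_{k=0}^n\frac{s_ks_{n-k}}{s_n^2}\,t^n\,\Pi_k(X)\,\Pi_{n-k}(Y).$$
It remains to take $4t^2\le\epsilon$. \endproof

\subsection{Sharpness}

\begin{remark}\label{RemSharp}
{\rm Let $X$ and $Y$ be the links of closed convex cones that are not linear spaces, and let $v_j\ge0$ be the conic intrinsic volumes of the second cone. The conic kinematic and Crofton formulas (\cite{SW}, Section 6.5) read
$$\Prob(X\cap\gamma Y\ne\emptyset)=\sum_{j\ge1}v_j\,\tau_j(X),\qquad\tau_{n+1-j}(Y)=2(v_j+v_{j+2}+\cdots).$$
Since $\tau_j(X)$ is non-decreasing in $j$, the probability is at least $\frac12\tau_j(X)\tau_{n+1-j}(Y)$ for each $j$. Together with $v_j\le\tau_{n+1-j}(Y)$, this proves \eqref{Convex}. Thus for convex cones the sum in Corollary \ref{CorTwo} is the probability of intersection, up to a factor $2n$.}
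\end{remark}

\begin{remark}
{\rm There is no converse inequality, even for semi-algebraic sets. Let $Y$ be a closed cap of angular radius $\pi/4$, and let $X$ be a finite set that meets every such cap. Then $X\cap\gamma Y$ is never empty. However $\tau_j(X)=0$ for $j<n$, so the sum reduces to $\tau_1(Y)$, which is exponentially small.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{ASS} M. Aizenman, R. Sims and S. L. Starr, \emph{Extended variational principle for the Sherrington--Kirkpatrick spin-glass model}, Phys. Rev. B 68 (2003), 214403.

\bibitem{ALMT} D. Amelunxen, M. Lotz, M. B. McCoy and J. A. Tropp, \emph{Living on the edge: phase transitions in convex programs with random data}, Inf. Inference 3 (2014), 224--294.

\bibitem{BK} L. Br\"ocker and M. Kuppe, \emph{Integral geometry of tame sets}, Geom. Dedicata 82 (2000), 285--323.

\bibitem{ChM} H.-B. Chen and J.-C. Mourrat, \emph{Free energy of non-convex multi-species spherical spin glasses}, arXiv:2609.32710.

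\bibitem{Che} W.-K. Chen, \emph{The Aizenman--Sims--Starr scheme and Parisi formula for mixed $p$-spin spherical models}, Electron. J. Probab. 18 (2013), no. 94.

\bibitem{Com} G. Comte, \emph{\'Equisingularit\'e r\'eelle: nombres de Lelong et images polaires}, Ann. Sci. \'Ec. Norm. Sup\'er. 33 (2000), 757--788.

\bibitem{CoM} G. Comte and M. Merle, \emph{\'Equisingularit\'e r\'eelle II: invariants locaux et conditions de r\'egularit\'e}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008), 221--269.

\bibitem{Dut} N. Dutertre, \emph{Principal kinematic formulas for germs of closed definable sets}, arXiv preprint, December 2020.

\bibitem{Fed} H. Federer, \emph{Curvature measures}, Trans. Amer. Math. Soc. 93 (1959), 418--491.

\bibitem{Fu} J. H. G. Fu, \emph{Curvature measures of subanalytic sets}, Amer. J. Math. 116 (1994), 819--880.

\bibitem{GG} S. Ghirlanda and F. Guerra, \emph{General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity}, J. Phys. A 31 (1998), 9149--9155.

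\bibitem{Gor} Y. Gordon, \emph{On Milman's inequality and random subspaces which escape through a mesh in $\R^n$}, Lecture Notes in Math. 1317, Springer, 1988, 84--106.

\bibitem{LL} J.-M. Lasry and P.-L. Lions, \emph{A remark on regularization in Hilbert spaces}, Israel J. Math. 55 (1986), 257--266.

\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{MT} M. B. McCoy and J. A. Tropp, \emph{The achievable performance of convex demixing}, arXiv:1309.7478.

\bibitem{Mec} E. Meckes, \emph{The random matrix theory of the classical compact groups}, Cambridge University Press, 2019.

\bibitem{MS} V. D. Milman and G. Schechtman, \emph{Global versus local asymptotic theories of finite-dimensional normed spaces}, Duke Math. J. 90 (1997), 73--93.

\bibitem{Mou} J.-C. Mourrat, \emph{The Parisi formula is a Hamilton--Jacobi equation in Wasserstein space}, Canad. J. Math. 74 (2022), 607--629; arXiv:1906.08471.

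\bibitem{OAI} OpenAI, \emph{The spherical perceptron with bi-orthogonally invariant disorder}, preprint, 2026, github.com/openai/math.

\bibitem{PanB} D. Panchenko, \emph{The Sherrington--Kirkpatrick model}, Springer, 2013.

\bibitem{PanS} D. Panchenko, \emph{The free energy in a multi-species Sherrington--Kirkpatrick model}, Ann. Probab. 43 (2015), 3494--3513.

\bibitem{SW} R. Schneider and W. Weil, \emph{Stochastic and integral geometry}, Springer, 2008.

\bibitem{Tal} M. Talagrand, \emph{Free energy of the spherical mean field model}, Probab. Theory Related Fields 134 (2006), 339--382.

\bibitem{Ver} R. Vershynin, \emph{Isoperimetry of waists and local versus global asymptotic convex geometries}, Duke Math. J. 131 (2006), 1--16.

\end{thebibliography}

\end{document}
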